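# The Price of Real-Time Operation in Distribution Grids with Deadline-Constrained Loads

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines how much network headroom a real-time controller needs in order to meet every deadline that a clairvoyant multi-period dispatch can meet. Loads arrive over time, each with an energy demand, a deadline, and a hard power limit. They share linear current and voltage constraints with nonnegative sensitivities. For networks with at most $n$ connection points and $n$ constraints, the worst-case headroom factor is $\Theta(\log n/\log\log n)$, independently of the number of loads, the horizon, and the time scales involved. The upper bound is attained by a deterministic algorithm that uses no forecasts and solves only linear programs. The lower bound holds for every causal controller, even with randomization or a perfect forecast of fixed length. On radial feeders, a factor $\Omega(\sqrt{\log n/\log\log n})$ is still necessary.

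## I. Introduction

This paper concerns the real-time operation of distributed energy resources (DERs) that must receive a given energy by a given time, such as electric vehicles (EVs). Feedback-based optimization [1]–[3] steers DERs along the solutions of a sequence of instantaneous optimal power flow problems. Its tracking guarantees take that sequence as given. In particular, Bernstein and Dall'Anese assume that each problem is strictly feasible [1, Assumption 3], and their experiments handle EV deadlines through a prescribed minimum charging rate.

With deadlines, however, the feasibility of later problems depends on earlier setpoints. We ask when a controller without forecasts can keep all of them feasible. There are three obstacles:

*c1)* Future arrivals are unknown, and their time scales can differ by arbitrary factors.

*c2)* Extra network capacity does not raise the power limit of a charger, so lost time may be unrecoverable.

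*c3)* Each DER loads many constraints, and different ones can bind at different times.

Earlier guarantees mostly concern one shared constraint. The gap between causal and clairvoyant operation appears in [4] and, as the *price of causality*, in [5]. Resource augmentation for EV charging is analyzed in [6]. Without c2), one constraint admits a constant factor [7]. With c2), one obtains the online machine minimization problem of Phillips et al. [8]. Its best published ratios are logarithmic [9] and doubly logarithmic [10] in the optimal number of machines, and the existence of a constant ratio is listed as open in [11].

For $m$ constraints and a known horizon $T$, committing each load on arrival against exponential prices, as in [12], gives a factor $O(\log(mT))$. Other work on multidimensional resources treats irrevocable machine assignment [13], offline scheduling with slack [14], or flow-time objectives [15]. We know of no earlier horizon-independent guarantee under c1)–c3), and of no lower bound that grows with the network.

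The contributions are the following:

*i)* A real-time algorithm that needs headroom $O(\log n/\log\log n)$ on every network of size $n$.

*ii)* A matching lower bound, and an unbounded lower bound on radial feeders.

*iii)* A causal rule for minimum charging rates that keeps the current and voltage constraints of [1] strictly feasible, under a condition of optimal order.

Several ingredients are borrowed. The newest-first order with laxity budgets comes from [9], and Lemma 2 is a variant of the laxity-reduction lemmas in [9], [10]. Exponential prices follow [12], the pressure updates are an instance of the local-ratio technique [16], and the flow condition goes back to [17]. Shifted grids and interval covering are standard tools of harmonic analysis. The adversaries resemble those of online load balancing [18].

## II. Preliminaries and System Model

*Notation:* Time is divided into integer slots. An interval is a set of consecutive slots, $|S|$ is the cardinality of $S$, $y^+:=\max\{y,0\}$, and logarithms are binary.

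A finite family of intervals has a subfamily with the same union $U$ that covers each slot at most twice. Hence, for nonnegative weights $\mu,\nu$ on slots,

$$\mu(J)\le\nu(J)\ \text{ for all } J \text{ in the family}\quad\Longrightarrow\quad \mu(U)\le2\nu(U). \tag{1}$$

### A. DER Model

A *request* $j$ consists of a connection point, an interval $I_j$ (its *window*) with first slot $r_j$, a power limit $\bar p_j$, and an energy $E_j\in(0,\bar p_j|I_j|]$. Its *laxity* is $\ell_j:=|I_j|-E_j/\bar p_j$.

An *instance* is a finite set of requests. A *schedule* consists of profiles $p_j$ supported on $I_j$, with $0\le p_j(t)\le\bar p_j$ and $\sum_tp_j(t)=E_j$. A *causal policy* chooses the powers of slot $t$ knowing only the requests with $r_j\le t$.

### B. Network Model

The network has $N$ connection points and $m$ current or voltage limits, linearized as in [1, Sec. II-B]. Divide each limit by the headroom left by the non-controllable loads, and let $\mathbf A\in\mathbb R^{m\times N}$ be the resulting sensitivity matrix.

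**Assumption 1.** The matrix $\mathbf A$ is constant, nonnegative, and has no zero column.

Units of power are chosen so that each column has largest entry $1$. Let $\mathbf a_j=(a_{ij})_i$ be the column of the connection point of request $j$. The *congestion* of a family of profiles is

$$\max_t\Big\|\sum\nolimits_j\mathbf a_jp_j(t)\Big\|_\infty .$$

An instance is *admissible* if some schedule has congestion at most $1$.

The *headroom factor* $\mathcal H(\mathbf A)$ is the infimum of all $C$ such that some causal policy schedules every admissible instance with congestion at most $C$. Power limits and deadlines are never relaxed. Let $\mathcal H(n)$ be the supremum of $\mathcal H(\mathbf A)$ over $m,N\le n$.

## III. Real-Time Allocation of Headroom

Fix $n\ge\max\{m,N\}$. Since $n$ is only an upper bound, we may assume that it exceeds a large absolute constant. Set

$$R:=\lfloor\tfrac14\log\log n\rfloor,\quad \rho:=2^{-R},\quad \gamma:=\rho/8,\quad \delta:=\rho^2/64,\quad G:=2n^2 .$$

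### A. Decomposing the Requests

A request is *tight* if $\ell_j\le\rho|I_j|$, and *loose* otherwise. Each loose request is replaced by a companion and a core at the same connection point.

The *companion* has window $I_j$, power limit $\gamma E_j/((1-\rho)|I_j|)$, and laxity $\rho|I_j|/2$. It is tight, its power limit is at most $\gamma\bar p_j$, and its energy is at least $(\gamma+4\delta)E_j$.

The core is defined through two nested grids, indexed by $\xi\in\{0,1\}$. At scale $k\ge0$, grid $\xi$ cuts time at the points

$$\xi\,\tfrac G2\sum\nolimits_{l<k}G^l+G^k\mathbb Z .$$

For $k\ge1$, cuts of different grids are at least $G^k/3$ apart. Let $G^h\le|I_j|<G^{h+1}$. Then $I_j$ lies in a cell of scale $h+2$ of one of the grids. Fix such a cell $F_j$, called the *frame*, and assign the request to the *class* $(\xi,\,h \bmod 3)$.

The *core* has power limit $\min\{\bar p_j,3nE_j/|I_j|\}$ and energy $(1-\delta)E_j$. Its window is the part of $I_j$ that starts at the first cut of scale $h-1$ of grid $\xi$ at or after $r_j$. If $h\le1$, its window is all of $I_j$. The frame is at most $2G^2$ times as long as this window.

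Cores are scheduled using the matrix $\hat{\mathbf A}:=\frac14\max\{\mathbf A,1/n\}$, with the maximum taken entrywise.

**Lemma 1.** Let the instance be admissible.

(i) For each row $i$ and each finite set $S$ of slots, the tight requests and the companions satisfy

$$\sum\nolimits_j a_{ij}\bar p_j\,(|S\cap I_j|-\ell_j)^+\le2|S| . \tag{2}$$

(ii) The cores form an admissible instance for $\hat{\mathbf A}$. □

### B. Priority Rule for Tight Requests

Let $\kappa$ be the least positive integer with $(2\rho)^{\kappa-1}\le1/(4n^2)$, so that $\kappa=O(\log n/R)$. Set $C_0:=300\kappa$ and $s_j:=\ell_j/(nC_0)$.

Order the tight requests and companions by arrival, with fixed tie-breaking. Each row $i$ runs the following rule separately on the requests with $w_j:=a_{ij}\bar p_j>0$.

In slot $t$, scan the requests with $t\in I_j$ from newest to oldest. Let $L_j(t)$ be the sum of $w_{j'}(1-u_{j'}(t))$ over the requests $j'$ scanned before $j$. Assign to $j$ the idle fraction

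$$u_j(t):=\min\Big\{1,\ \Big(s_jL_j(t)-\sum\nolimits_{t'<t}u_j(t')\Big)^+\Big\}. \tag{3}$$

Request $j$ is offered power $\bar p_j(1-u)$, where $u$ is the largest idle fraction assigned to it by any row.

### C. Market for Cores

In this subsection, $I_j,\bar p_j,E_j$ refer to a core, and $\mathbf a_j$ and congestion refer to $\hat{\mathbf A}$.

A *market* on a frame $F$ keeps reservations $Z_i(t)$ for $t\in F$, initially zero. They determine prices, a potential, and the cost of a profile:

$$\Lambda_i(t):=2^{Z_i(t)/12},\qquad \Phi:=\sum\nolimits_{i,t}\Lambda_i(t),\qquad c_j(x):=\sum\nolimits_t\boldsymbol\Lambda(t)^{\mathsf T}\mathbf a_j\,x(t).$$

Each core is simulated by $R$ copies, and its *output* is their average power. Copies start *free* and may become *frozen*. A core with a free copy is *open*. Its free copies share a plan $x_j$, the energy $e_j$ delivered so far, a budget $\theta_j$, and a pressure $\pi_j$.

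In slot $s$, let $\mathcal X_j$ be the set of profiles $x$ on $I_j\cap[s,\infty)$ such that

$$0\le x(t)\le\bar p_j,\qquad e_j+\sum\nolimits_tx(t)\ge(1-\delta)E_j,\qquad c_j(x)\le\theta_j .$$

The market keeps $x_j\in\mathcal X_j$ for all open cores, with joint congestion at most $2$. Cores enter one at a time, at the start of their windows. Each entry triggers [M1] and [M2].

**[M1] Entry.** Give the new core a cheapest plan among its schedules that have congestion at most $1$ on their own. Set its budget to $\theta_j^0:=c_j(x_j)$, and set $\pi_j:=0$. Then, for every open core, save a trimmed plan $\tilde x_j$, obtained from $x_j$ by deleting the slots with $\boldsymbol\Lambda(t)^{\mathsf T}\mathbf a_j>2^Rn^{16}/\delta$.

**[M2] Repair.** If there are plans $x_j\in\mathcal X_j$ for the open cores with joint congestion at most $2$, adopt them and stop. Otherwise:

- **[M2a]** If some $\mathcal X_j$ is empty, raise its $\pi_j$ to $\theta_j$. If none is empty, separation gives weights $\nu_i(t)\ge0$ of total mass $1$ such that the numbers
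$$g_j:=\min_{x\in\mathcal X_j}\sum\nolimits_t\boldsymbol\nu(t)^{\mathsf T}\mathbf a_jx(t)$$
satisfy $\sum_jg_j>2$. Raise each $\pi_j$ at rate $g_j$ until some pressure equals its budget.
- **[M2b]** For one core with $\pi_j=\theta_j$, freeze one copy with profile $\tilde x_j$ and add $\mathbf a_j\tilde x_j$ to $Z$. Double $\theta_j$, reset $\pi_j:=0$, and repeat [M2].

**[M3] Dispatch.** In slot $t$, after all entries, solve the following program over the cores with $t\in I_j$:

$$\max\ \sum_j\frac{\theta_j^0}{E_j}\,y_j(t)\quad\text{s.t.}\quad\sum_j\mathbf a_jy_j(t)\le\frac{2^R}{\delta}\mathbf 1,\quad 0\le y_j(t)\le\min\Big\{\bar p_j,\ E_j-\sum_{t'<t}y_j(t')\Big\}.$$

Free copies draw $\max\{x_j(t),y_j(t)\}$. Frozen copies follow their frozen profiles.

Step [M2] terminates because every pass freezes a copy. Step [M3] preserves $x_j\in\mathcal X_j$ once the elapsed slot is removed from the plan.

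### D. Real-Time Algorithm

Each of the six classes keeps a stack of markets. In each slot, the following steps are performed.

**[S1]** Remove the markets whose frames have ended.

**[S2]** Process the cores whose windows start now, longest frame first. Offer each core to the top market of its class. That market accepts if the average of $\|\boldsymbol\Lambda(t)\|_1$ over $F_j$ is at most $n^{11}$. If it refuses, or if the stack is empty, push a new market on the frame $F_j$ and enter the core there.

**[S3]** Run [M3] in every market. Only the top two markets of each stack are *powered*. The others continue their simulation unchanged, but their outputs are discarded.

**[S4]** Give each tight request the power offered by the priority rule. Give each loose request the power offered to its companion, plus $1-\gamma$ times the powered output of its core. Cut off the physical supply once $E_j$ has been delivered.

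The algorithm is causal and does not need to know the horizon. Apart from elementary updates, each step is a linear program.

## IV. Performance Analysis

The two components are analyzed first. All proofs are in the Appendix.

**Proposition 1.** Under (2), the priority rule offers every tight request and every companion at least its energy, with congestion at most $C_0$. □

**Proposition 2.** Suppose that the cores entering a market on $F$ are admissible for $\hat{\mathbf A}$.

(i) At all times, $\Phi\le2m|F|$.

(ii) If $\theta_j^0\le n^{16}E_j$ for all these cores, then each output respects its power limit and delivers at least $(1-2\delta)E_j$. The outputs have congestion at most

$$C_1:=2^R/\delta+5+216\,(\log n)/R .\qquad\square$$

**Theorem 1.** Under Assumption 1, the algorithm [S1]–[S4] schedules every admissible instance with congestion at most

$$C:=C_0+48\,C_1=O(\log n/\log\log n).\qquad\square$$

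**Theorem 2.**

(i) For each integer $K\ge1$, there is a meshed network with line limits, $m,N\le(K+1)^K$, and $\mathcal H(\mathbf A)\ge K/5$.

(ii) For each integer $q\ge2$, there is a radial feeder with line and voltage limits, $m,N\le2(q+1)^{q^2}$, and $\mathcal H(\mathbf A)\ge q/3$.

Both bounds also hold for the expected congestion of randomized policies, and for policies that see all arrivals a fixed number of slots in advance. □

**Corollary 1.** $\mathcal H(n)=\Theta(\log n/\log\log n)$. On radial feeders, the worst-case factor is $\Omega(\sqrt{\log n/\log\log n})$. □

Three consequences are worth recording.

1. *Feedback optimization.* Suppose that an instance has a schedule with congestion at most $1/(2C)$. Run the algorithm on the instance scaled by $2C$, scale its powers back, and use them as minimum charging rates, capped by the remaining demand. These rates satisfy every network constraint with margin $1/2$ in every slot. Any setpoints at or above them meet all deadlines, so the remaining freedom can be optimized by the feedback method of [1]. By Theorem 2, no causal rule for the DER operating sets achieves this with a factor of smaller order.

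2. *Unknown optimum.* Start a fresh copy of the algorithm whenever the optimal congestion of the revealed requests exceeds a doubling estimate, as in [9]. This gives competitive ratio $4C$ for peak minimization.

3. *One constraint.* For $m=N=1$, the factor is an absolute constant. With equal power limits, the fractional powers of each slot can be laid out on machines by the wrap-around rule. This yields a constant ratio for the problem of [8].

## V. Worst-Case Networks

This section describes the networks used in Theorem 2. Each is a small perturbation of an ideal matrix.

*Meshed network.* Index the rows by the strings in $\{0,\dots,K\}^K$. For each string $w$ of length less than $K$ and each $v\in\{1,\dots,K\}$, create a connection point $(w,v)$. Its column equals $1$ on rows with prefix $wv$, equals $1/K$ on rows with prefix $w0$, and vanishes elsewhere.

To realize this matrix $\mathbf A$ in a linear resistive network, take one bus per row and one per column. Join each bus to the substation with unit conductance, and join row bus $i$ to column bus $b$ with conductance $\epsilon A_{ib}$. The grounded Laplacian has a nonnegative inverse, whose $(i,b)$ entry is $\epsilon A_{ib}+O(\epsilon^2)$. Limit the line from the substation to each row bus to $\epsilon$. The sensitivity matrix then tends to $\mathbf A$ as $\epsilon\to0$.

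*Radial feeder.* Let $K=q^2$. Take the tree of strings over $\{0,\dots,q\}$ of length at most $K$, rooted at the substation. The connection points are the nonempty strings. The ideal matrix has one row for each leaf, summing the powers at its prefixes. It also has one row for each non-leaf, summing the powers at its children.

To realize it, join each non-leaf of length $k-1$ to a junction by a line of unit resistance and limit $\epsilon^k$. Join the junction to each child by a line of resistance $\epsilon^{-k}$. Measure power at strings of length $k$ in units of $\epsilon^k$, and limit the voltage drop at each leaf to $1$. In the linearized branch-flow model, the sensitivity matrix tends to the ideal one as $\epsilon\to0$.

## VI. Concluding Remarks

This paper determined the order of the headroom needed to serve deadline-constrained loads without forecasts. It depends only on the size of the network, and it is unbounded even on radial feeders.

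The exact order for radial feeders remains open between Theorem 2(ii) and Theorem 1. The analysis uses a linear model with constant headroom and nonnegative sensitivities. It does not cover discharging storage, cross-phase sensitivities of mixed sign, or setpoint tracking at the substation. The constants are large and were not optimized.

## Appendix

### A. Proof of Lemma 1

Let $p^*$ be a schedule with congestion at most $1$.

(i) A tight request receives at least $\bar p_j(|S\cap I_j|-\ell_j)$ within $S$ under $p^*$. The original tight requests therefore contribute at most $|S|$ to (2).

A companion contributes only if $|S\cap I_j|\ge\rho|I_j|/2$. By (1), the union $U$ of these windows has $|U|\le4|S|/\rho$. The corresponding loose requests are served within $U$, so their energies satisfy $\sum a_{ij}E_j\le|U|$. The companions thus contribute at most $\gamma|U|/(1-\rho)\le|S|$.

(ii) Fix a connection point. Consider its loose requests whose limit is lowered to $\hat p_j:=3nE_j/|I_j|$, and let $Y(t)\le1$ be their total power under $p^*$. By the max-flow min-cut theorem, they can be served with the new limits and total power at most $Y(t)+1/n$, provided that for every $S$,

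$$\sum\nolimits_j(E_j-\hat p_j|I_j\setminus S|)^+\le\sum\nolimits_{t\in S}(Y(t)+1/n).$$

A positive term requires $(3n-1)|I_j\setminus S|<|I_j\cap S|$. By (1), the union $U$ of these windows has $|U\setminus S|\le|S|/n$. The left side is at most $\sum_{t\in U}Y(t)$, which proves the inequality.

Rescheduling in this way adds at most $1/n$ at each connection point. The congestion is then at most $2$ for $\mathbf A$, and at most $4$ for $\max\{\mathbf A,1/n\}$. Finally, delaying a window removes at most $|I_j|/G$ slots, and hence at most $3nE_j/G\le\delta E_j$ energy. ∎

### B. Proof of Proposition 1

Fix a row. Taking $S=I_j$ in (2) gives $w_j\le4$.

**Lemma 2.** For every finite set $S$,

$$\sum_{j:\ |S\cap I_j|\ge\ell_j/n^2}w_j|S\cap I_j|\le16\kappa|S| .$$

*Proof.* For $\lambda\in(0,1]$, let $S_\lambda\supseteq S$ be the union of the intervals $J$ with $|S\cap J|\ge\lambda|J|$. By (1), $|S_\lambda|\le2|S|/\lambda$.

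If $I_j\not\subseteq S_\lambda$, each maximal run $J$ of $S_\lambda\cap I_j$ is adjacent to a slot outside $S_\lambda$. Thus $|S\cap J|<\lambda(|J|+1)\le2\lambda|J|$. In all cases,

$$|S_\lambda\cap I_j|\ge\min\{|I_j|,\ |S\cap I_j|/(2\lambda)\}.$$

Assign to each $j$ in the sum the largest $\lambda\in\{(2\rho)^k:0\le k<\kappa\}$ with $4\lambda\ell_j\le|S\cap I_j|$. Such a value exists by the choice of $\kappa$. Maximality and $\ell_j\le\rho|I_j|$ give $\lambda\ge|S\cap I_j|/(2|I_j|)$. Hence

$$|S_\lambda\cap I_j|-\ell_j\ge|S\cap I_j|/(4\lambda).$$

By (2) applied to $S_\lambda$, the requests assigned to each $\lambda$ contribute at most $16|S|$. ∎

Call $j$ *running* at $t$ if $u_j(t)<1$. A running request occupies the heights from $L_j(t)$ to $L_j(t)+w_j(1-u_j(t))$. These ranges tile $[0,L(t)]$, where $L(t)$ is the total load in the simulation of this row.

Let $\tau_j(t):=\sum_{t'\le t}u_j(t')$. By (3), $u_j(t)<1$ implies $\tau_j(t)\ge s_jL_j(t)$, and $u_j(t)>0$ implies $\tau_j(t)\le s_jL_j(t)$. Also, $\tau_j$ grows by at most $1$ per slot. Therefore, if $j$ is running at $t$ and $0<z\le L_j(t)$, then

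$$\big|\{t'\in[r_j,t]:\ L_j(t')\ge L_j(t)-z\}\big|\ge s_jz . \tag{4}$$

It suffices to prove that $L(t)<C_0$ for all $t$. Indeed, each row then assigns to $j$ a total idle time of at most $s_jC_0=\ell_j/n$, and there are at most $n$ rows. Suppose instead that $L(t_0)\ge C_0$.

*Step 1: growing sets of slots.* We construct sets $S_0,S_1,\dots$, in which each slot $t\in S_k$ carries a height $x\in[0,L(t)]$. Start from $S_0=\{t_0\}$ with height $C_0$.

At a slot $t\in S_k$ of height $x$, a *candidate* is a running request with $x/2\le L_j(t)<x$. Its *depth* is $x-L_j(t)$. It is *expanding* if

$$s_j\,(x-L_j(t))\ge8\,|S_k\cap[r_j,t]| .$$

If no candidate is expanding, call $t$ *terminal* and set $z:=x/2$. Otherwise, let $j^*$ be the expanding candidate of least depth, and let $z$ be that depth.

Stop if at least half of $S_k$ is terminal. Otherwise, select the latest nonterminal slot $t$, discard the nonterminal slots in $[r_{j^*},t]$, and repeat. The selected intervals are disjoint and cover all nonterminal slots.

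For each selected $t$, put into $S_{k+1}$ all $t'\in[r_{j^*},t]$ with $L_{j^*}(t')\ge x-2z$. Give them height $x-2z$ and parent $t$. By (4), there are at least $s_{j^*}z\ge8|S_k\cap[r_{j^*},t]|$ of them, so $|S_{k+1}|\ge4|S_k|$.

The instance is finite, so the construction stops at some index $d$. Set $S:=S_d$, $S_{d+1}:=\emptyset$, and $\tilde S_k:=S_k\cup S_{k+1}$. Then $|\tilde S_k|\le5\cdot4^{k-d}|S|$.

*Step 2: blocks of requests.* Fix a terminal $t_d\in S$, with ancestors $t_0,\dots,t_{d-1}$ and associated values $z_0,\dots,z_d$. The definition of the heights gives $\sum_kz_k=C_0/2$.

Let $\mathcal B_k$ consist of the candidates at $t_k$ with depth in $(z_k/2,z_k]$. By the tiling, their weights $w_j$ sum to at least $z_k/2$ for $k<d$, and to at least $z_d/2-4$ for $k=d$.

For $k<d$, every member of $\mathcal B_k$ is $j^*$ or older, whereas every candidate at $t_{k+1}$ is strictly newer than $j^*$. Hence the blocks are disjoint, and $t_d\in[r_j,t_k]$ for all $j\in\mathcal B_k$. Moreover,

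$$s_jz_k\le16\,|\tilde S_k\cap[r_j,t_k]|\qquad(j\in\mathcal B_k). \tag{5}$$

For $j=j^*$, this follows from the construction of $S_{k+1}$. The other members satisfy it because they are not expanding.

*Step 3: counting.* Call a slot of $S$ *exceptional* if, for some $k\le d$, it lies in an interval $J$ with $80|S\cap J|<2^{d-k}|\tilde S_k\cap J|$. By (1), index $k$ produces at most $2^{k-d}|S|/8$ exceptional slots. Thus at least $|S|/4$ slots are terminal and not exceptional.

Take $t_d$ among these. If $z_k\ge2^{k-d}$ and $j\in\mathcal B_k$, then (5) gives

$$|S\cap I_j|\ge2^{d-k}s_jz_k/1280\ge s_j/1280\ge\ell_j/n^2,$$

since $1280C_0\le n$. The remaining values $z_k$ sum to less than $2$. So $t_d$ lies in the windows of requests counted in Lemma 2 whose total weight is at least $C_0/4-5$.

Summing over $t_d$ gives $(C_0/4-5)|S|/4\le16\kappa|S|$. This contradicts $C_0=300\kappa$. ∎

### C. Proof of Proposition 2

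Prices only increase, so it suffices to prove (i) for their final values. Let $p^*$ be a schedule of the cores with congestion at most $1$, and let $c_j^*$ be the cost of $p_j^*$ at the final prices. Then

$$\theta_j^0\le c_j^*,\qquad\sum\nolimits_jc_j^*\le\Phi . \tag{6}$$

Let $\Theta$ be the sum of the budgets exhausted in [M2b].

*Step 1: growth of the potential.* Consider one entry, during which core $j$ freezes $k_j$ copies. Fix $(i,t)$ and put $v_j:=a_{ij}\tilde x_j(t)$. The saved plans have joint congestion at most $3$, so $\sum_jv_j\le3$. By convexity,

$$2^{\sum_jk_jv_j/12}-1\le\sum\nolimits_j\frac{v_j}{12}\,(2^{k_j}-1).$$

Multiply by the price at step [M1] and sum over $(i,t)$. At that step, $c_j(\tilde x_j)\le\theta_j$. Hence $\Phi$ grows by at most $\frac1{12}\sum_j\theta_j(2^{k_j}-1)$, which is one twelfth of the budgets exhausted during the entry. Therefore

$$\Phi\le m|F|+\Theta/12 . \tag{7}$$

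*Step 2: starved cores.* Call $j$ *starved* if, for some $s$,

$$\sum\nolimits_{t<s}y_j(t)<\sum\nolimits_{t<s}p_j^*(t)-\delta E_j .$$

Let $\boldsymbol\lambda(t)$ be optimal multipliers for the network constraints in [M3]. Complementary slackness gives

$$\frac{2^R}{\delta}\sum_t\|\boldsymbol\lambda(t)\|_1\le\sum_{t,j}\frac{\theta_j^0}{E_j}\,y_j(t)\le\sum_j\theta_j^0\le\Phi .$$

Let $j$ be starved, and let $t<s$ satisfy $y_j(t)<p_j^*(t)$. Then $y_j(t)$ is strictly below both of its upper bounds, so $\boldsymbol\lambda(t)^{\mathsf T}\mathbf a_j\ge\theta_j^0/E_j$. These slots carry more than $\delta E_j$ of the energy of $p_j^*$. Consequently,

$$\delta\sum_{j\text{ starved}}\theta_j^0\le\sum_{t,j}\boldsymbol\lambda(t)^{\mathsf T}\mathbf a_jp_j^*(t)\le\sum_t\|\boldsymbol\lambda(t)\|_1\le\delta\,2^{-R}\Phi . \tag{8}$$

*Step 3: pressure.* Call a budget $\theta$ of core $j$ *suspect* if $j$ is starved or $\theta<c_j^*$. The budgets of $j$ are $2^k\theta_j^0$ for $0\le k<R$. By (6) and (8), the suspect budgets sum to at most $2\Phi+\Phi$.

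If the current budget of an open core is not suspect, the remaining part of $p_j^*$ belongs to $\mathcal X_j$. Thus an empty set $\mathcal X_j$ always has a suspect budget. In the other case of [M2a], the rates $g_j$ of the cores with non-suspect budgets sum to at most $1$, while all rates sum to more than $2$.

It follows that at least half of all pressure is applied to suspect budgets. No budget absorbs more than its own value, so $\Theta\le6\Phi$. Together with (7), this proves (i).

*Step 4: service and congestion.* A copy that is never frozen delivers at least $(1-\delta)E_j$. Every plan costs at most $2^Rn^{16}E_j$, so trimming removes at most $\delta E_j$ energy. Each frozen copy therefore delivers at least $(1-2\delta)E_j$. All copies respect the power limit.

The entries of $\hat{\mathbf A}$ are at least $1/(4n)$. By trimming, $Z_i(t)$ can grow during an entry only if, at step [M1],

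$$\Lambda_i(t)\le4n\cdot2^Rn^{16}/\delta\le n^{18}.$$

It then grows by at most $3R$. Hence $Z_i(t)\le216\log n+3R$.

Frozen copies contribute at most $Z_i(t)/R$ to the load, and free copies at most $2+2^R/\delta$. This proves (ii). ∎

### D. Proof of Theorem 1

Here $I_j,\bar p_j,E_j$ refer to the original requests. Fix a class. The scales of its frames differ by multiples of three, so a core enters only at a cut of every shorter frame scale in its class. Combined with the order in [S2], this has two consequences:

- When a core is offered, every market on the stack has a frame containing the frame of that core.
- After core $j$ enters, no core with a longer frame enters until $F_j$ ends.

*Each market satisfies Proposition 2.* Admissibility follows from Lemma 1(ii). A uniform profile over the window of a core is a time average of an admissible profile, so it is allowed in [M1]. By the acceptance rule, its cost per unit of energy is at most $2G^2n^{11}\le n^{16}$. The same bound holds for the first core of a new market, where all prices equal $1$.

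*Refusals are rare.* Consider a market on $F$. Frames are nested or disjoint, and prices only increase. By Proposition 2(i), the union of the frames it refuses has size at most

$$\Phi/n^{11}\le2|F|/n^{10}. \tag{9}$$

*Little output is discarded.* Let core $j$ enter market $\mathcal M$. Until $F_j$ ends, the markets pushed directly on top of $\mathcal M$ have frames inside $F_j$ and disjoint lifetimes. Each lifetime contains the window of the core that opened that market, so it is at least $1/(2G^2)$ times the length of its frame. These frames therefore have total length at most $2G^2|F_j|$.

Market $\mathcal M$ is unpowered only within frames refused by these markets. By (9), this occurs in at most

$$4G^2|F_j|/n^{10}\le64|I_j|/n^2$$

slots of $F_j$. The power limit of the core is at most $3nE_j/|I_j|$, so the discarded energy is at most $192E_j/n\le\delta E_j$.

*Conclusion.* The powered output of the core delivers at least

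$$(1-2\delta)(1-\delta)E_j-\delta E_j\ge(1-4\delta)E_j .$$

By Lemma 1(i) and Proposition 1, the loose request is thus offered at least

$$(\gamma+4\delta)E_j+(1-\gamma)(1-4\delta)E_j\ge E_j,$$

at power at most $\gamma\bar p_j+(1-\gamma)\bar p_j=\bar p_j$. Tight requests are served by Proposition 1.

At most twelve markets are powered at once, and $\mathbf A\le4\hat{\mathbf A}$. The congestion is therefore at most $C_0+48C_1$. Finally, $2^R/\delta\le64(\log n)^{3/4}$, which gives the stated order. ∎

### E. Proof of Theorem 2

Suppose that nonnegative matrices $\mathbf A'$ tend to $\mathbf A$. Since $\mathbf A$ has no zero column, $\|\mathbf A'\mathbf p\|_\infty/\|\mathbf A\mathbf p\|_\infty\to1$ uniformly over nonzero $\mathbf p\ge0$. Instances can be rescaled, so $\mathcal H(\mathbf A')\to\mathcal H(\mathbf A)$. It therefore suffices to prove the bounds $K/4$ and $q/2$ for the ideal matrices of Section V. Fix a deterministic causal policy.

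(i) Define a recursive game on a string $w$ of length $k$ and an interval $Q$ of length $2^{K-k}$. If $k=K$, declare $w$ the *hot row* of the single slot in $Q$. Otherwise:

1. Release one request at each point $(w,v)$, with window $Q$, power limit $1$, and energy $E=|Q|/4$.
2. Play the game on $w0$ and the first half of $Q$.
3. Let $e_v$ be the energy that request $v$ has received so far, and choose $\sigma$ minimizing $e_v$.
4. Play the game on $w\sigma$ and the second half of $Q$.

Start from the empty string. The resulting instance is admissible. In each call, serve request $\sigma$ at power $1/2$ during the first half, and the other requests at power $1/2$ during the second half.

To check this, fix a slot and compare any row with the hot row of that slot. Each position before their first disagreement contributes at most $1/(2K)$ to the load on that row. The first disagreement contributes at most $1/2$, and later positions contribute nothing. The total is at most $1$.

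Now sum, over all slots, the load that the policy places on the hot row. The requests of one call contribute

$$\frac1K\sum\nolimits_ve_v+(E-e_\sigma)\ge E=|Q|/4 .$$

The calls at each of the $K$ depths tile the horizon. The average load on the hot row is therefore at least $K/4$.

(ii) Use a similar game with $|Q|=q^{K-k}$. Release requests at the children $w1,\dots,wq$, each with window $Q$, power limit $1$, and energy $|Q|/q$. Split $Q$ into $q$ equal parts. Recurse on $w0$ in the first part, let $\sigma$ index the least-served request, and recurse on $w\sigma$ in each remaining part.

A clairvoyant schedule serves $\sigma$ in the first part, and one other request in each remaining part. In every slot, it serves one point at each depth, and that point is a child of a node on the path to the hot leaf but is not itself on the path. No served point is an ancestor of another, so the congestion is $1$.

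Suppose that the policy has congestion below $q/2$. The row summing the children of $w$ then limits request $\sigma$ to at most $|Q|/(2q)$ energy in the first part. It receives at least $|Q|/(2q)$ afterwards, all of which loads the hot leaf. Summing over calls gives an average hot load of at least $K/(2q)=q/2$, a contradiction.

*Randomization and forecasts.* The expected schedule of a randomized policy is deterministic and causal. Its congestion is at most the expected congestion, so the same bounds apply.

For a forecast of $W$ slots, multiply all durations and energies by an integer $M>W$. Choose each $\sigma$ at the time $W$ slots before the relevant half or part ends. The chosen request can receive at most $W$ further units of energy before that end. For fixed $K$ and $q$, the bounds change by $O(W/M)$, which vanishes as $M\to\infty$. ∎
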